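\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}

\title[Compact Orbits of Weyl Chamber Flows]{A Central Limit Theorem for the Compact Orbits of Weyl Chamber Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct families of compact orbits of Weyl chamber flows on congruence quotients whose fluctuations around Haar measure obey a Gaussian law. The construction applies to every restriction of the flow which has a compact orbit, in all types except $E_8$, $F_4$ and $G_2$. On compact quotients it follows that every invariant distribution of total mass zero is a limit of rescaled individual periodic measures. The proof rests on a joint equidistribution theorem of all orders, with a power saving, for Hecke correspondences of smooth modulus.
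\end{abstract}

\maketitle

\section{Introduction}

The closed orbits of a transitive Anosov flow carry essentially all of its ergodic theory. They detect coboundaries \cite{livsic}, they approximate every invariant measure \cite{sigmund}, and their periods satisfy a central limit theorem \cite{lalley}. These results depend on gluing orbit segments freely, which is impossible for irreducible higher-rank actions. There the first cohomology trivializes \cite{ks94}, even for H\"older cocycles over restrictions with almost rank one factors \cite{vinhage}, and invariant measures are scarce \cite{ekl}. The known results on compact orbits of Weyl chamber flows concern their number and their limit measures \cite{elmv,dang-li}.

Invariant {\it distributions}, on the other hand, remain abundant, since they are the obstructions to the cohomological equation of top degree. A.~and S.~Katok conjectured that periodic orbits account for all such obstructions, and proved this for toral automorphisms \cite{kk}, extending work of Veech \cite{veech}. For $SL(2,\R)^k/\Gamma$, Ram\'irez \cite{ramirez} solved the equation in the kernel of the invariant distributions and left open their relation to closed orbits.

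Here we show that, at the scale of the square root of the volume, compact orbits in higher rank are as flexible as in rank one. Analogues of the theorems of Lalley and Sigmund both hold at that scale. A central limit theorem for Haar-random starting points is available \cite{bg}, but it gives no information on compact orbits. For these, a variance was computed on the modular surface in \cite{lrs}, and we are not aware of an earlier limit law in higher rank.

\subsection*{Statement of Main Results and Proof Scheme}

The terminology is explained in the next two subsections. In all three statements, $\alpha$ is a restriction of a Weyl chamber flow on a congruence quotient $X$, not of type $E_8$, $F_4$ or $G_2$, and $\alpha$ {\it has at least one compact orbit}. For a compact orbit $\mc O$ with invariant probability measure $\mu_{\mc O}$, put
\[ \Delta_{\mc O}=\sqrt{\vol \mc O}\,(\mu_{\mc O}-\mu), \]
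where $\mu$ is the Haar probability measure.

\begin{theorem}\label{thm:main}
There is a sequence of random compact orbits $\mc O_j$, each taking finitely many values, with $\vol\mc O_j\to\infty$ in probability, such that for every H\"older function $f$ the variables $\Delta_{\mc O_j}(f)$ converge in law to a centered Gaussian of variance $\sigma^2(f)$.
\end{theorem}

\begin{theorem}\label{thm:dense}
If $X$ is compact, the set $\{\Delta_{\mc O}:\mc O \text{ a compact orbit}\}$ is weak-$*$ dense in the space of real $\alpha$-invariant distributions which annihilate the constants.
\end{theorem}

No linear combinations are taken in Theorem \ref{thm:dense}. We also obtain a one-sided form of the Liv\v sic property, which contains the top degree assertion of the Katok--Katok conjecture for these actions in the H\"older and smooth categories.

\begin{corollary}\label{cor:livsic}
Let $f\in C^s(X)$, $0<s\le\infty$. The following are equivalent:
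\begin{enumerate}[(a)]
\item $f-\mu(f)$ is a coboundary, with transfer functions locally of class $C^{s'}$ for all $s'<s$;
\item $\mu_{\mc O}(f)$ is the same for all compact orbits;
\item $\Delta_{\mc O}(f)$ is bounded above as $\mc O$ ranges over the compact orbits;
\item $\sigma^2(f)=0$.
\end{enumerate}
\end{corollary}

In particular, Haar measure maximizes the integral of a H\"older function only if that function is cohomologous to a constant.

The orbit $\mc O_j$ is a random Hecke translate, of modulus $q_j$, of the given compact orbit. We choose the moduli so that its volume is only $q_j^{o(1)}$ (Section \ref{sec:moduli}). The moments of a period are then sums of $q_j^{o(1)}$ correlations between Hecke orbits, and any power saving for these correlations suffices. That saving is Theorem \ref{thm:joint}, the main new tool. It is a version, of all orders, of the mixing conjecture of Michel and Venkatesh. For that conjecture see \cite{khayutin,bbk}, and for pairs of Hecke orbits on the modular surface see \cite{blomer-michel,assing}. Our method is different and requires the modulus to have only small prime factors. We remove these factors in stages to show that very few base points can correlate with a given weight, and then identify those points by a closing argument.

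\begin{remark}
Several ideas are borrowed. Moduli for which a unit group has small image go back to \cite{apr}, and were used for nonvanishing problems by Rohrlich \cite{rohrlich}. Chevalley's theorem \cite{chevalley} enters as in Veech's approach to the toral case. Lemma \ref{lem:near} is the equidistribution in stages of \cite{emv}. Proposition \ref{prop:descent} is modeled on the $q$-analogue of van der Corput's method and on list decoding of tensor product codes \cite{ggr}. The passage from congruences to equalities resembles that in \cite{bourgain-gamburd}. Section \ref{sec:coboundary} combines the collating formula of \cite{bott-tu} with a regularity argument in the spirit of \cite{fks}.
\end{remark}

\begin{remark}
We make no claim about the family of all compact orbits ordered by volume. Non-congruence lattices and twisted flows are not treated. The three excluded types are those without a minuscule cocharacter.
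\end{remark}

\subsection*{Restrictions of Weyl Chamber Flows}

Let $\bG$ be a connected adjoint $\Q$-simple group such that $G=\bG(\R)^\circ$ is noncompact, and let $\widetilde{\bG}$ be its simply connected cover. The {\it type} is that of the simple factors of $\bG$ over $\mathbb C$. Let $\Gamma_0\subset G$ be a lattice containing the image of a congruence subgroup of $\widetilde{\bG}(\Q)$. It need not be cocompact. Let $A$ be the identity component of a maximal $\R$-split torus, and $M$ any compact subgroup centralizing $A$. We call $X=\Gamma_0\backslash G/M$ a {\it congruence quotient}, and identify functions on $X$ with $M$-invariant functions on $\Gamma_0\backslash G$.

A {\it restriction of the Weyl chamber flow} is the action $\alpha$ on $X$, by right translations, of a nontrivial closed subgroup $B\cong\R^k\times\Z^l$ of $A$. No genericity is assumed. The Anosov Weyl chamber flow, where $B=A$ and $M$ is maximal, always has a compact orbit \cite{pr}. Examples include $SL(n,\Z)\backslash SL(n,\R)$, the compact quotients defined by division algebras, and irreducible congruence quotients of $SL(2,\R)^n$.

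\subsection*{Periods and Coboundaries}

Volumes of orbits refer to a fixed Haar measure on $B$. Functions are real valued. The H\"older and $C^s$ conditions include boundedness, and are uniform with respect to a left invariant metric on $G$. Put
\[ \sigma(f,g)=\int_B\Big(\int_X f(xa)g(x)\,d\mu(x)-\mu(f)\mu(g)\Big)da,\qquad \sigma^2(f)=\sigma(f,f). \]
The integral converges by exponential mixing, and $\sigma$ is symmetric and positive semidefinite. Let the vector fields $V_1,\dots,V_k$ and the elements $a_1,\dots,a_l$ generate $B$. A function $f$ is a (top degree) {\it coboundary} if
\[ f=\sum_{i=1}^k V_iu_i+\sum_{i=1}^l\big(u_{k+i}\circ\alpha(a_i)-u_{k+i}\big) \]
in the sense of distributions, for continuous {\it transfer functions} $u_i$. Mollifying along $\R^k$ shows that a coboundary has integral zero over every compact orbit.

\section{Hecke Correspondences and the Relative Height}\label{sec:hecke}

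Fix a maximal $\Q$-torus $\bT\subset\bG$ and a H\"older exponent $\theta\in(0,1]$. The letters $C$ and $c$ denote positive constants depending on the fixed data, which may change from line to line.

Regard $\bG$ as a subgroup of $SL(\mf g)$. We write matrices in a basis of a lattice $L\subset\mf g_\Q$ which is stable under the maximal compact subgroup of $\bT(\Q_\ell)$ for every prime $\ell$. Let $\|g\|$ be the larger of the operator norms of $g^{\pm1}$, and let $\Omega_R=\{x\in G:\|x\|\le R\}$. For $\xi\in\bG(\Q)$, let $D(\xi)$ be the least common denominator of $\xi$ and $\xi^{-1}$. A congruence between rational matrices always presupposes that their denominators are prime to the modulus.

Let $n_0$ be a sufficiently divisible integer. For $\ell\nmid n_0$, let $U_\ell\subset\widetilde{\bG}(\Q_\ell)$ be the preimage of $\bG(\Z_\ell)$. For $\ell\mid n_0$, let $U_\ell=\exp\{Z:\ad Z\equiv0 \bmod n_0\}$. The image $\Gamma$ of $\widetilde{\bG}(\Q)\cap\prod U_\ell$ is a torsion free subgroup of finite index in $\Gamma_0$. The normal subgroups $\Gamma(n)=\{\gamma\in\Gamma:\gamma\equiv1\bmod n_0n\}$ satisfy
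\begin{equation}\label{eq:levels}
[\Gamma:\Gamma(n)]\le n^C,\qquad \xi\,\Gamma(nD(\xi)^2)\,\xi^{-1}\subset\Gamma(n)\quad(\xi\in\bG(\Q)).
\end{equation}
We write $\E_{\nu\in\Gamma(n)}$ for the average of a function which factors through a congruence quotient. By strong approximation, reductions to coprime moduli are independent. By the Lang--Weil bound, a polynomial of bounded degree which is not identically zero on $\bG$ modulo $\ell$ vanishes modulo $\ell$ on a proportion $O(1/\ell)$ of $\Gamma$.

A function $F$ on $G$ has {\it level $n$} if it is left $\Gamma(n)$-invariant. Its mean on $\Gamma(n)\backslash G$ is $\int F$, and its H\"older norm, which includes the supremum, is $\|F\|_\theta$. If $\xi\in\bG(\Q)$, $a\in\bG(\R)$ and $\xi a\in G$, then $z\mapsto F(\xi za)$ has level $nD(\xi)^2$, the same mean as $F$, and norm at most $\|a\|\|F\|_\theta$.

\subsection{The spectral gap}

Our only automorphic input is property $(\tau)$ \cite{clozel,cou}, in the adelic form of \cite[Theorem 1.11 and \S3]{gmo}. The constant there is polynomial in the index of the level subgroup, and H\"older functions are covered by smoothing.

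\begin{theorem}
If $F,F'$ have level $n$, $\int F=0$, $a\in G$, and $\xi$ is in the image of $\widetilde{\bG}(\Q)$, then
\begin{equation}\label{eq:tau}
\Big|\int F(\xi za)F'(z)\,dz\Big|\ll n^C\big(D(\xi)\|a\|\big)^{-c}\|F\|_\theta\|F'\|_\theta .
\end{equation}
\end{theorem}

A {\it weight} on $\Gamma(n)$ is a function bounded by $1$ which factors through a congruence quotient.

\begin{lemma}\label{lem:equi}
The bound \eqref{eq:tau} holds for all $\xi\in\bG(\Q)$ and $a\in\bG(\R)$ with $\xi a\in G$. Moreover, if $\xi\in\bG(\Q)\cap G$, $x\in G$, $\Psi$ is a weight, and $F$ has level $n$ and mean zero, then
\begin{equation}\label{eq:equi}
\E_{\beta\in\Gamma}\big|\E_{\nu\in\Gamma(n)}\Psi(\nu)F(\xi\nu\beta x)\big|\ll(n\|x\|)^CD(\xi)^{-c}\|F\|_\theta .
\end{equation}
When $\Psi=1$, the same bound holds for each individual $\beta$.
\end{lemma}

\begin{proof}
By the local Cartan decompositions, the $\Gamma$-orbit of the lattice $L'=\xi^{-1}L$ has $\gg D(\xi)^c$ elements. If $D(\xi\nu\xi^{-1})\le H$, then $\nu L'$ lies between $DL'$ and $D^{-1}L'$ for some $D\le H$, which leaves $H^C$ possibilities. Taking $H$ to be a small power of $D(\xi)$, we see that the mean of $D(\xi\nu\xi^{-1})^{-c}$ over $\Gamma$ decays like a power of $D(\xi)$. Each $\xi\nu\xi^{-1}$ lifts to $\widetilde{\bG}(\Q)$. Normalize $\|F\|_\theta=1$ and expand the square to get
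\begin{equation}\label{eq:L2}
\int\big|\E_{\nu\in\Gamma(n)}\Psi(\nu)F(\xi\nu za)\big|^2dz\le\E_{\nu\in\Gamma(n)}\Big|\int F(\xi\nu\xi^{-1}z)F(z)\,dz\Big|\ll n^CD(\xi)^{-c}.
\end{equation}
In \eqref{eq:tau} we may replace $F(\xi za)$ by $\E_\nu F(\xi\nu za)$, so \eqref{eq:L2} gives the decay in $D(\xi)$. For the decay in $\|a\|$, write $a=a'w$ with $a'\in G$ and $w$ in a fixed finite set, and apply the theorem to $a'$ and the level $n$ function $\E_\nu F(\xi\nu zw)$. Take the geometric mean of the two bounds.

The left side of \eqref{eq:equi} is a function $W(x)\ge0$ on $\Gamma\backslash G$ with $\|W\|_\theta\le1$. A ball of radius $\rho\le1$ about $x$ has measure $\gg(\rho/\|x\|)^C$, so $\int W\gg(W(x)/\|x\|)^C$. Now use \eqref{eq:L2}. If $\Psi=1$, the inner average depends only on $\beta$ modulo $\Gamma(n)$, which gives the last assertion.
\end{proof}

We call $\Gamma(n)\gamma\Omega_R$, $\gamma\in\Gamma$, a {\it cell} of level $n$. For $R\ge2$, its indicator function has a Lipschitz majorant of level $n$, bounded norm, and mean at most $R^C/[\Gamma:\Gamma(n)]$. By reduction theory, the complement of $\Gamma\Omega_R$ has such a majorant with mean $O(R^{-c})$. So Lemma \ref{lem:equi} gives a constant $c_1\in(0,1)$ such that, for large $R$,
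\begin{equation}\label{eq:cusp}
\mathbb P_{\nu\in\Gamma(n)}\big(\xi\nu\beta x\notin\Gamma\Omega_R\big)\le R^{-2c_1}\quad\text{if } n\le R,\ x\in\Omega_R,\ \beta\in\Gamma,\ D(\xi)\ge R^C .
\end{equation}

\subsection{Admissible moduli}

\begin{definition}
A sufficiently large prime $p$ is {\it admissible} if $\bT$ splits over $\Q_p$ and there is $h_p\in\bT(\Q)\cap G$ which is integral away from $p$ and lies in $\lambda(p)\bT(\Z_p)$. Here $\lambda$ is a cocharacter which has weights $0,\pm1$ on $\mf g$ and is nontrivial on every absolutely simple factor. A {\it modulus} is a squarefree product $q$ of admissible primes, and $h_q=\prod_{p\mid q}h_p$.
\end{definition}

Such a $\lambda$ exists by our assumption on the type. Let $E_0\ni\sqrt{-1}$ be a Galois splitting field of $\bT$, and let $E$ be its Hilbert class field. Every large prime $p$ which splits completely in $E$ is admissible. Indeed, let $\varpi$ generate a prime of $E_0$ above $p$ and put $h_p=N_{E_0/\Q}(\lambda(\varpi))$. This lies in $G$ because $\bT(E_0\otimes\R)$ is connected.

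We have $D(h_q)=q$. By the Iwahori factorization, $h_pgh_p^{-1}\in\bG(\Z_p)$ whenever $g\in\bG(\Z_p)$ is trivial modulo $p$. Hence
\begin{equation}\label{eq:minuscule}
h_q\Gamma(nq)h_q^{-1}\subset\Gamma(n)\qquad\text{if }(n,q)=1.
\end{equation}
For functions $F_1,\dots,F_r$ of level $n$ prime to $q$, and a weight $\Psi$ on $\Gamma(n)/\Gamma(nq)$, define
\[ K^\Psi_q(y_1,\dots,y_r)=\E_{\nu\in\Gamma(n)}\Psi(\nu)\prod_iF_i(h_q\nu y_i),\qquad K_q=K_q^1 . \]
This has level $nq$ in each variable, and $K_q$ is invariant under the diagonal action of $\Gamma(n)$. If $q=q_1q_2$, then
\begin{equation}\label{eq:factor}
K_q^\Psi(y_1,\dots,y_r)=\E_{\nu\in\Gamma(n)}K_{q_2}^{\Psi_\nu}(h_{q_1}\nu y_1,\dots,h_{q_1}\nu y_r),
\end{equation}
where the weights $\Psi_\nu$ do not depend on the $y_i$ and equal $1$ if $\Psi=1$. To see this, represent $\Gamma(n)/\Gamma(nq_2)$ by elements $\nu'\in\Gamma(nq_1^3)$, write $h_{q_2}\nu'h_{q_1}\nu=h_q(h_{q_1}^{-1}\nu'h_{q_1})\nu$, and set $\Psi_\nu(\nu')=\Psi(h_{q_1}^{-1}\nu'h_{q_1}\nu)$.

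\subsection{Pairs of small height}

\begin{definition}
The {\it height of $b\in\Gamma$ relative to $q$} is
\[ H_q(b)=\min\{d\,D(\zeta)\|\zeta\| : d\mid q,\ \zeta\in\bG(\Q),\ b\equiv\zeta\bmod q/d\}. \]
\end{definition}

It is symmetric and submultiplicative, depends only on $b$ modulo $q$, and satisfies $H_{q_1q_2}\le q_1H_{q_2}$. At most $O((nH)^C)$ classes of $\Gamma/\Gamma(nq)$ have height at most $H$.

Suppose $b\equiv\zeta\bmod q/d$. Put $\rho=b\zeta^{-1}$ and $\omega_\gamma=h_q\gamma\rho\gamma^{-1}h_q^{-1}$ for $\gamma\in\Gamma$. Then, for $x,y\in G$,
\begin{equation}\label{eq:rewrite}
h_q\gamma by=\omega_\gamma h_d\cdot h_{q/d}\gamma x\cdot a,\qquad a=x^{-1}\zeta y .
\end{equation}

\begin{lemma}\label{lem:omega}
Let $(n,q)=1$ and $n'=n(dD(\zeta))^6$.
\begin{enumerate}[(a)]
\item If $F$ has level $n$, then $z\mapsto F(\omega_\gamma h_dza)$ has level $n'$ and depends only on $\gamma$ modulo $\Gamma(n')$.
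\item If $(d,\zeta)$ realizes $H_q(b)$, then for each $c>0$ there is $c'>0$ such that $\E_{\gamma\in\Gamma}D(\omega_\gamma)^{-c}\ll(dD(\zeta))^{-c'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The element $\omega_\gamma$ is integral at the primes of $q/d$, so $D(\omega_\gamma h_d)$ divides $d^3D(\zeta)$. This gives the level. For $\nu\in\Gamma(n')$ we have $\omega_{\nu\gamma}\omega_\gamma^{-1}=h_q[\nu,\gamma\rho\gamma^{-1}]h_q^{-1}$. The commutator lies in $\Gamma(nd)$ by \eqref{eq:levels} and is trivial modulo $q/d$. Now apply \eqref{eq:minuscule}.

(b) The $p$-parts $D_p(\omega_\gamma)$ are independent. They equal $D_p(\zeta)$ for $p\nmid d$, and are at least $p^{-2}D_p(\zeta)$ for $p\mid d$. So it suffices to show, for $p\mid d$, that $\omega_\gamma$ is $p$-integral with probability $O(1/p)$.

Decompose $L\otimes\Z_p=L_+\oplus L_0\oplus L_-$ under $\lambda$. Integrality means that $\rho$ preserves $\gamma^{-1}(L_+\oplus pL_0\oplus p^2L_-)$. Suppose this has probability larger than $C/p$. The conjugates of $L_+$ span $\mf g$ modulo $p$, so by the Lang--Weil bound the spaces $\gamma^{-1}L_+$ in question already span. The lattices in question therefore sum to $L\otimes\Z_p$, and $\rho$ is $p$-integral. By the Lang--Weil bound again, $\rho$ modulo $p$ lies in every conjugate of the parabolic subgroup stabilizing $L_+$. These conjugates intersect trivially, since $\bG$ is adjoint and $\lambda$ is nontrivial on each factor. Thus $b\equiv\zeta\bmod p$, contradicting the minimality of $(d,\zeta)$.
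\end{proof}

\begin{lemma}\label{lem:near}
Let $R\ge2$, let $n\le R$ be prime to $q$, and let $F,F'$ have level $n$ and norm at most $1$, with $\int F=0$. Let $x,y\in\Omega_R$, $b\in\Gamma$ and $H=H_q(b)$. For every weight $\Psi$ and every $\beta\in\Gamma$,
\[ \big|\E_{\nu\in\Gamma(n)}\Psi(\nu)F(h_q\nu\beta by)F'(h_q\nu\beta x)\big|\le R^CH^{-c}+e(\beta), \]
where $e\ge0$ and $\E_{\beta\in\Gamma}\,e(\beta)\le(RH)^Cq^{-c}$. When $\Psi=1$, one may take $e$ to be constant.
\end{lemma}

\begin{proof}
Let $(d,\zeta)$ realize $H$ and put $\gamma=\nu\beta$. By \eqref{eq:rewrite}, the product of the two functions is $\psi_\gamma(h_{q/d}\gamma x)$, where $\psi_\gamma(z)=F(\omega_\gamma h_dza)F'(h_dz)$. Since $\|a\|\ge\|\zeta\|/R^2$, Lemmas \ref{lem:equi} and \ref{lem:omega}(b) give
\begin{equation}\label{eq:mean}
\E_{\gamma\in\Gamma}\Big|\int\psi_\gamma\Big|\le R^CH^{-c}.
\end{equation}
Restricting $\gamma$ to a coset of $\Gamma(n)$ costs a factor $R^C$, and this gives the first term. There are at most $(RH)^C$ functions $\psi_\gamma-\int\psi_\gamma$, each of level $n'$ and norm at most $(RH)^C$. Split the average over $\nu$ into cosets of $\Gamma(n')$, apply \eqref{eq:equi} with $\xi=h_{q/d}$ to each of these functions on each coset, and add. This bounds the remaining term.
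\end{proof}

\section{Joint Equidistribution}\label{sec:joint}

\begin{theorem}\label{thm:joint}
For every $r$ there is $C_r$ such that the following holds for all large $Q$. Let $q\ge Q^{C_r}$ be a modulus whose prime factors are at most $Q$, and let $n\le Q$ be prime to $q$. For $1\le i\le r$, let $F_i$ have level $n$ and $\|F_i\|_\theta\le Q$, and let $x_i\in\Omega_Q$ and $\beta_i\in\Gamma$. If $H_q(\beta_i^{-1}\beta_j)\ge Q^{C_r}$ for all $i\ne j$, then
\[ \Big|\E_{\nu\in\Gamma(n)}\prod_{i=1}^rF_i(h_q\nu\beta_ix_i)-\prod_{i=1}^r\int F_i\Big|\le Q^{-1}. \]
\end{theorem}

We argue by induction on $r$, the case $r=1$ being Lemma \ref{lem:equi}. Subtracting means, expanding the product, and replacing $Q$ by a power, we may assume that {\it all $F_i$ have mean zero and norm at most $1$}. For the rest of the section, $R$ is large, and $n$ and the prime factors of all moduli are at most $R$. We abbreviate $\mathsf G_q=\Gamma/\Gamma(nq)$.

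Fix a net $\mc N\subset\Omega_R$ with at most $R^C$ points, so fine that moving one variable from a point of $\Omega_R$ to the nearest point of $\mc N$ changes any $K_q^\Psi(\beta_1y_1,\dots,\beta_ry_r)$ by at most $R^{-2}$.

\subsection{Lists}

Let $m\in\{1,2\}$, and fix $m$ of the functions $F_i$. The {\it list} of a weight $\Psi$ is
\[ \mc L^m_q(\Psi,\delta)=\{\beta\in\mathsf G_q^m:|K_q^\Psi(\beta y)|\ge\delta\text{ for some }y\in\Omega_R^m\}, \]
where products of tuples are taken coordinatewise.

\begin{proposition}\label{prop:descent}
There is $c_2\in(0,1/2)$ with the following property. Suppose $q=q_1q_2$, $R^C\le q_1\le q^{c_2}$ and $\delta\ge R^{-c_1}$. Then there is $\mc E\subset\mathsf G_q^m$, which is empty if $m=1$ and has density at most $q^{-c}$ if $m=2$, such that for every $\Psi$,
\[ |\mc L^m_q(\Psi,\delta)\setminus\mc E|\le R^C\max_{\Psi'}|\mc L^m_{q_2}(\Psi',\delta/4)|. \]
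\end{proposition}

\begin{proof}
Write $\Phi_y(\nu)=\prod_iF_i(h_q\nu y_i)$, so that $K_q^\Psi(y)=\langle\Psi,\Phi_y\rangle$ in $L^2(\Gamma(n)/\Gamma(nq))$. Call $\beta$ and $\beta b$ {\it neighbors} if $H_q(b_i)\le q_1^4$ for all $i$. There are at most $q_1^C$ such $b$.

For each such $b$, each $y\in\mc N^m$ and each $i$, apply Lemma \ref{lem:near} in the variable $\beta_i$. If $m=2$, the two factors belonging to the other coordinate serve as the weight. If $m=1$, the weight is $1$. By Markov's inequality, if $c_2$ is small, there is a set $\mc E$ as in the statement outside of which
\[ |\langle\Phi_{\beta by},\Phi_{\beta y}\rangle|\le R^C\big(\max_iH_q(b_i)\big)^{-c}+\delta^2/16 \]
for all these $b$ and $y$. The right side exceeds $\delta^2/8$ for at most $R^C$ values of $b$.

Consequently, let $\mc S$ be a set of mutual neighbors, disjoint from $\mc E$, with $|\langle\Psi,\Phi_{\beta y}\rangle|\ge\delta/2$ for all $\beta\in\mc S$ and one $y\in\mc N^m$. For suitable signs,
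\[ \frac{\delta^2}4|\mc S|^2\le\Big\|\sum_{\beta\in\mc S}\pm\Phi_{\beta y}\Big\|^2\le R^C|\mc S|+\frac{\delta^2}8|\mc S|^2 , \]
and hence $|\mc S|\le R^C$.

Now count $\mc L_q^m(\Psi,\delta)\setminus\mc E$. At the cost of a factor $R^C$, we may fix $y\in\mc N^m$ and count those $\beta$ with $|K^\Psi_q(\beta y)|\ge\delta/2$. Choose representatives for them in $\Gamma^m$. By \eqref{eq:factor} and \eqref{eq:cusp}, for each of them a proportion at least $\delta/8$ of the $\nu$ satisfy
\[ |K_{q_2}^{\Psi_\nu}(h_{q_1}\nu\beta y)|\ge\delta/4\quad\text{and}\quad h_{q_1}\nu\beta_iy_i\in\Gamma\Omega_R\ \text{ for all } i. \]
At the cost of a factor $8/\delta$, we may assume that one $\nu$ serves for all $\beta$. Write $h_{q_1}\nu\beta_i=\beta_i'\eta_i$ with $\beta_i'\in\Gamma$ and $\eta_iy_i\in\Omega_R$. Then $\beta'\in\mc L_{q_2}^m(\Psi_\nu,\delta/4)$, $D(\eta_i)=q_1$ and $\|\eta_i\|\le R^2$. If $\beta$ and $\tilde\beta$ have the same image in $\mathsf G_{q_2}^m$, then $\beta_i^{-1}\tilde\beta_i\equiv\eta_i^{-1}\tilde\eta_i\bmod q_2$, so $H_q(\beta_i^{-1}\tilde\beta_i)\le q_1^3R^4\le q_1^4$. Each fiber of $\beta\mapsto\beta'$ thus consists of mutual neighbors, and has at most $R^C$ elements.
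\end{proof}

\begin{corollary}\label{cor:list}
For every $\eps>0$ there is $J$ such that, if $R$ is large and $q\ge R^J$, then $|\mc L_q^1(\Psi,R^{-c_1/2})|\le q^\eps$ for every $\Psi$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:descent} repeatedly, each time removing from the current modulus $q'$ a divisor between $q'^{\,c_2}/R$ and $q'^{\,c_2}$. Such a divisor exists because the primes are at most $R$. Stop when $q'\le q^{\eps'}$. For $J$ large in terms of $\eps'$, the hypotheses hold at each step, and the number $s$ of steps is bounded in terms of $\eps'$. The list then has at most $R^{Cs}|\mathsf G_{q'}|\le R^{C(s+1)}q^{C\eps'}$ elements. Choose $\eps'$ small and then $J$ large.
\end{proof}

\subsection{Two points}

We prove Theorem \ref{thm:joint} for $r=2$. Take $R$ to be a power of $Q$ such that $\delta=R^{-c_1/3}\le1/(2Q)$. Put $b=\beta_2^{-1}\beta_1$ and suppose that $|K_q(\beta_1x_1,\beta_2x_2)|\ge\delta$. We show that $H_q(b)\le R^C$, provided $q$ exceeds a large power of $R$.

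Factor $q=q_1q_2$ with $q^{c_3}/R\le q_1\le q^{c_3}$, where $c_3$ is a small constant. By \eqref{eq:factor} and \eqref{eq:cusp}, for a proportion at least $\delta/4$ of the classes $\nu\in\Gamma(n)/\Gamma(nq_1)$ we can write
\[ h_{q_1}\nu\beta_1=\gamma_1\eta'_\nu,\qquad h_{q_1}\nu\beta_2=\gamma_2\eta_\nu, \]
where $\gamma_i\in\Gamma$, the points $\eta'_\nu x_1$ and $\eta_\nu x_2$ lie in $\Omega_R$, and $|K_{q_2}(\gamma_1\eta_\nu'x_1,\gamma_2\eta_\nu x_2)|\ge\delta/2$. By \eqref{eq:minuscule}, we may choose $\eta_\nu$ and $\eta_\nu'$ to depend only on the class of $\nu$.

Losing a factor $R^C$, assume that $\gamma_2$ lies in a fixed coset $\Gamma(n)\tau$, and that $\eta_\nu x_2$ has a fixed nearest point $x_0\in\mc N$. By diagonal invariance, $\tau\gamma_2^{-1}\gamma_1$ then belongs to $\mc L^1_{q_2}(\Psi,\delta/4)$ for the single weight $\Psi(\nu')=F_2(h_{q_2}\nu'\tau x_0)$. Corollary \ref{cor:list} gives a set $\mc S$ of classes $\nu$, of density at least $R^{-C}q^{-\eps}$, on which $\gamma_2^{-1}\gamma_1=\eta_\nu b\,\eta_\nu'^{-1}$ is constant modulo $q_2$.

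Fix $\nu_0\in\mc S$, and put $w_\nu=\eta_{\nu_0}^{-1}\eta_\nu$ and $w_\nu'=\eta_{\nu_0}'^{-1}\eta'_\nu$. Then $b^{-1}w_\nu b\equiv w'_\nu \bmod q_2$. Let $\pi:\operatorname{End}(\mf g)\to\ad\mf g\cong\mf g$ be the orthogonal projection for the trace form. It is rational and equivariant, so
\begin{equation}\label{eq:closing}
b^{-1}\pi(w_\nu)\equiv\pi(w_\nu')\bmod q_2\qquad(\nu\in\mc S).
\end{equation}

We claim that the vectors $\pi(w_\nu)$, $\nu\in\mc S$, span $\mf g$. Otherwise a primitive integral linear form $\varphi$ vanishes on them. Choose a prime $\ell\nmid n_0nq$ of the size of a small fixed power of $q_1$, and represent the classes $\nu$ in $\Gamma(n\ell)$. For $\nu\in\mc S$ we then have
\[ \varphi\big(\pi(\eta_{\nu_0}^{-1}\gamma_2^{-1}h_{q_1}\beta_2)\big)\equiv0\bmod\ell. \]
The function $\varphi\circ\pi$ is not identically zero on $\bG$ modulo $\ell$, since its differential at the identity is $\varphi$. So $\gamma_2$ is confined to a proportion $O(1/\ell)$ of $\Gamma/\Gamma(\ell)$, and $h_{q_1}\nu\beta_2x_2$ lies in the corresponding cells. By Lemma \ref{lem:equi}, this has probability at most $R^C/\ell+(R\ell)^Cq_1^{-c}$, which is bounded by a fixed negative power of $q_1$. For $\eps$ small this contradicts the density of $\mc S$, proving the claim.

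Choose a basis among the $\pi(w_\nu)$ and clear denominators. Then \eqref{eq:closing} becomes $b^{-1}P\equiv P'\bmod q_2$, where $P,P'$ are integer matrices with entries at most $q_1^C$ and $\det P\ne0$. Let $q_3$ be the part of $q_2$ prime to $\det P$. Then $q/q_3\le q_1^C$ and $b^{-1}\equiv\zeta\bmod q_3$, where $\zeta=P'P^{-1}$. Each of the finitely many integer polynomials defining $\bG$ takes at $\zeta$ a value whose numerator is divisible by $q_3$ and has size at most $q_1^C$. If $c_3$ is small, these values vanish. Hence $\zeta\in\bG(\Q)$ and $H_q(b)\le q^{Cc_3}$. For $c_3$ small, Lemma \ref{lem:near} now gives $\delta\le R^CH_q(b)^{-c}+\delta/2$. Therefore $H_q(b)\le R^C$. \qed

\subsection{The Main Induction}

Let $r\ge3$, and take $R$ and $\delta$ as above. Constants may now depend on $r$. Factor $q=q'q_*$ with $R^J\le q_*\le R^{J+1}$, where $J$ is a large constant, and put $\mathsf G=\mathsf G_{q_*}$. Let $\mc Z\subset\mathsf G^{r-1}$ be the set of $(\gamma_2,\dots,\gamma_r)$ such that
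\[ |K_{q_*}(\gamma_1y_1,\dots,\gamma_ry_r)|\ge\delta\quad\text{for some }\gamma_1\in\mathsf G\text{ and }y_1,\dots,y_r\in\Omega_R. \]

We claim that $\mc Z$ has density at most $q_*^{-c}$, with $c$ independent of $J$. Fix $\gamma_4,\dots,\gamma_r$. The choices of $\gamma_1$, and of $y_1,y_4,\dots,y_r\in\mc N$, define at most $R^C|\mathsf G|$ weights $\Psi$. The pair $(\gamma_2,\gamma_3)$ must lie in $\mc L^2_{q_*}(\Psi,\delta/2)$ for one of them. Factor $q_*=q_1q_2$ with $q_*^{c_2}/R\le q_1\le q_*^{c_2}$. Absorbing one of the two variables into the weight and using Corollary \ref{cor:list}, we find
\[ |\mc L^2_{q_2}(\Psi',\delta/8)|\le R^C|\mathsf G_{q_2}|\,q_*^{c_2/4}\qquad\text{for all }\Psi'. \]
The set $\mc E$ of Proposition \ref{prop:descent} does not depend on $\Psi$. So the possible pairs have density at most
\[ \frac{|\mc E|}{|\mathsf G|^2}+\frac{R^C|\mathsf G|\,|\mathsf G_{q_2}|\,q_*^{c_2/4}}{|\mathsf G|^2}\le q_*^{-c}+\frac{R^Cq_*^{c_2/4}}{q_1}. \]
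This proves the claim when $J$ is large.

By \eqref{eq:factor}, the correlation to be estimated is the average of $K_{q_*}$ at the tuples $(h_{q'}\nu\beta_ix_i)_i$. The summand depends only on $\nu$ modulo $\Gamma(nq')$, so we may average over $\nu\in\Gamma(nq_*)$. Apply the theorem for $r-1$ points, with modulus $q'$, level $nq_*$ and parameter $(nq_*)^C$, to the majorants of cells. This is permitted for $C_r$ large, because $H_{q'}\ge H_q/q_*$. It shows that $(h_{q'}\nu\beta_ix_i)_{i\ge2}$ lies in any given product of cells with probability at most $R^C|\mathsf G|^{1-r}$. Summing over $\mc Z$ and using \eqref{eq:cusp}, we bound the correlation by
\[ \delta+rR^{-2c_1}+R^Cq_*^{-c}. \]
For $J$ large this is at most $1/Q$, and Theorem \ref{thm:joint} is proved. \qed

\section{Moduli with Short Periods}\label{sec:moduli}

Let $\Lambda\subset\Gamma\cap\bT(\Q)$ be a nontrivial subgroup. It is free abelian of finite rank. Put $\Lambda(q)=\Lambda\cap\Gamma(q)$.

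\begin{proposition}\label{prop:moduli}
There are moduli $q_j\to\infty$ such that, with $N_j=[\Lambda:\Lambda(q_j)]$:
\begin{enumerate}[(i)]
\item $N_j=q_j^{o(1)}$, and every prime factor of $q_j$ is at most $N_j^3$;
\item for every $\eps>0$, the number of $t\in\Lambda/\Lambda(q_j)$ with $H_{q_j}(t)\le H$ is $O_\eps(H^\eps)$, uniformly in $j$;
\item for every $H$ and all large $j$, if $t\in\Lambda$, $t\equiv\zeta\bmod q_j/d$ and $dD(\zeta)\|\zeta\|\le H$, then $\zeta\in\Lambda$ and $t\in\zeta\Lambda(q_j)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:block}
Let $\mc P$ be a set of admissible primes of positive natural density, and let $\eps>0$. For all large $Y$ there is a product $u>1$ of $O_\eps(1)$ distinct primes of $\mc P\cap(Y,2Y]$ such that $[\Lambda:\Lambda(p)]\ge p^{1/3}$ for all $p\mid u$, and
\[ [\Lambda(u/d):\Lambda(u)]\le d^\eps\qquad\text{for all }d\mid u. \]
\end{lemma}

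\begin{proof}
Fix $t\ne1$ in $\Lambda$. We have $t^m\equiv1$ modulo at most $O(m)$ primes. So only $O(Y^{2/3})$ primes up to $2Y$ violate the first condition, and we discard them.

By Brun's sieve \cite[Theorem 2.2]{hr}, for all but $o(Y/\log Y)$ primes $p\le2Y$, the number $p-1$ has a prime factor $\ell_p$ between $\log^2Y$ and $e^{\sqrt{\log Y}}$. The cofactor $(p-1)/\ell_p$ takes at most $2Y/\log^2Y$ values. So for any fixed $s$ and large $Y$, some $s$ of our primes share a cofactor. Let $u_0$ be their product. Since $\bT$ splits at these primes, $\Lambda/\Lambda(u_0)$ has exponent at most $Y^2$. Hence $[\Lambda:\Lambda(u_0)]<u_0^\eps$ if $s\eps>2\operatorname{rank}\Lambda$.

Let $u\mid u_0$ maximize $u^\eps/[\Lambda:\Lambda(u)]$. Then $u>1$, and comparing $u$ with $u/d$ gives the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moduli}]
Let $m$ be a prime power and $\xi\in\bT(\Q)\setminus\bT(E)^m$. Since $\sqrt{-1}\in E$, an element of $E$ which becomes an $m$-th power in $E(\mu_m)$ is already one in $E$ \cite{chevalley}. Chebotarev's theorem therefore provides a set $\mc P(\xi,m)$ of admissible primes, of positive density, at which $\xi$ is not an $m$-th power in $\bT(\mathbb F_p)$. There are countably many such sets.

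For each $j\ge j_0$, take $u_j$ from Lemma \ref{lem:block} with $Y=2^j$, one of these sets, and an exponent $\eps_j$. By varying the data slowly, we arrange that $\eps_j\to0$, that $u_j$ has at most $j$ prime factors, and that every set is used infinitely often. Put $q_j=u_{j_0}\cdots u_j$. Then $q_{j+1}\ll q_j^5$. The sum of $p^{-\eps}$ over all primes used converges for every $\eps>0$, so $q_j$ has $O_\eps(H^\eps)$ divisors up to $H$. The group $\Lambda(q_j/d)/\Lambda(q_j)$ embeds in the product of the corresponding groups for the $u_i$, so
\begin{equation}\label{eq:kernel}
[\Lambda(q_j/d):\Lambda(q_j)]\ll_\eps d^\eps\qquad(d\mid q_j).
\end{equation}
This proves (i).

For (ii), let $i$ be least with $q_i>2H^3$, so that $q_i\ll H^{15}$. If $i>j$, the trivial bound $N_j$ suffices. Otherwise fix $d\le H$. Two distinct matrices with $D(\zeta)\|\zeta\|\le H$ cannot be congruent modulo an integer larger than $2H^2$. So in a congruence $t\equiv\zeta\bmod q_j/d$, the matrix $\zeta$ is determined by $t$ modulo $q_i$, and takes at most $N_i$ values. Given $d$ and $\zeta$, the number of classes $t$ is bounded by \eqref{eq:kernel}. Multiplying the three counts gives (ii).

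For (iii), we first show the following. If $\Lambda'\subset\bT(\Q)$ is finitely generated, $\Lambda_1$ has finite index in it, and $d$ is fixed, then for large $j$ every element of $\Lambda'$ which is trivial modulo $q_j/d$ lies in $\Lambda_1$. We may assume that the index is a power of a prime $\ell$. The elements of $\bT(E)$ having a power in $\Lambda'$ form a finitely generated group, by the $S$-unit theorem. So $\Lambda'\cap\bT(E)^m\subset\Lambda_1$ for some power $m$ of $\ell$. Each of the finitely many cosets $\xi\Lambda'^m$ outside $\Lambda_1$ is excluded as soon as $q_j/d$ has a large prime factor in $\mc P(\xi,m)$.

Now only finitely many pairs $(d,\zeta)$ are relevant in (iii). If one occurs for infinitely many $j$, then $\zeta$ satisfies the equations of $\bT$ modulo infinitely many primes, so $\zeta\in\bT(\Q)$. Put $\Lambda'=\langle\Lambda,\zeta\rangle$ and apply the previous paragraph to $t^{-1}\zeta$. If $\zeta\notin\Lambda$, a subgroup $\Lambda_1\supset\Lambda$ of finite index omitting $\zeta$ gives a contradiction. If $\zeta\in\Lambda$, the choice $\Lambda_1=\Lambda(d)$ gives $t\in\zeta\Lambda(q_j)$.
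\end{proof}

\section{The Law of the Periods}

\subsection{The orbits}

After conjugating $A$, $B$ and $M$, we may assume that the orbit of $\Gamma_0M$ is compact. A torsion free subgroup of finite index in $\Gamma_0\cap BM\cap\bG(\Q)$ projects isomorphically onto a lattice in $B$. It is therefore abelian, and it consists of semisimple elements. So the identity component of its Zariski closure is a $\Q$-torus, and we choose $\bT$ to contain this torus.

Put $\Lambda=\Gamma\cap BM\cap\bT(\Q)$. We denote the projection to $B$ by a bar, and let $\mc F$ be a bounded fundamental domain for the lattice $\bar\Lambda\subset B$. Take $q=q_j$ and $N=N_j$ from Proposition \ref{prop:moduli}. Note that $N\to\infty$ by (i). For $\gamma$ uniform in $\Gamma/\Gamma(q)$, define
\[ \mc O_j=\Gamma_0h_q\gamma BM . \]
By \eqref{eq:minuscule}, every element of $\bar\Lambda(q)$ is a period of $\mc O_j$, so this orbit is compact.

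\begin{lemma}\label{lem:primitive}
With probability tending to $1$, the period lattice of $\mc O_j$ is exactly $\bar\Lambda(q)$.
\end{lemma}

\begin{proof}
A further period can be written as $\bar ta$ with $t\in\Lambda$ and $a\in\mc F$. It forces
\begin{equation}\label{eq:return}
h_q\gamma t\in\Gamma_0h_q\gamma M\mc F^{-1}.
\end{equation}
Fix $t$ and a large constant $J$. By Lemma \ref{lem:near} if $H_q(t)\le N^{JC_2}$, and by Theorem \ref{thm:joint} otherwise, the pair $(h_q\gamma,h_q\gamma t)$ is equidistributed with error $e\ll H_q(t)^{-c}+N^{-J}$ against products of functions of norm $1$.

Cover $\Omega_R$ by balls $U$ of radius $\rho$ with bounded overlap. Since $BM$ has positive codimension, the $\rho$-neighborhood of $UM\mc F^{-1}$ has measure $O(\rho)$. So \eqref{eq:return} has probability $O(R^{-c}+R^C\rho+(R/\rho)^Ce)$, which is $O(e^c)$ for suitable $R$ and $\rho$. By Proposition \ref{prop:moduli}(ii), if $J$ is large, the classes with $H_q(t)>H$ contribute $O(H^{-c})+o(1)$ in total.

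By (iii), for large $j$ the other classes force $\Gamma_0h_q\gamma M$ to have a nontrivial period of size bounded in terms of $H$. Such points lie in a closed null set. By Lemma \ref{lem:equi}, the probability of this event tends to zero. Let $H\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Assume $\mu(f)=0$ and put $F(z)=\int_{\mc F}f(za)\,da$. On the event of Lemma \ref{lem:primitive}, we have $\vol\mc O_j=N|\mc F|$ and $\Delta_{\mc O_j}(f)=|\mc F|^{-1/2}S_j$, where
\[ S_j=N^{-1/2}\sum_{t\in\Lambda/\Lambda(q)}F(h_q\gamma t). \]
Unfolding gives
\[ v:=\sum_{t\in\Lambda}\int F(zt)F(z)\,dz=|\mc F|\,\sigma^2(f). \]
It therefore suffices to show that $\E S_j^r$ tends to $0$ for odd $r$, and to $(r-1)!!\,v^{r/2}$ for even $r$. We have
\[ \E S_j^r=N^{-r/2}\sum_{t_1,\dots,t_r}I(t_1,\dots,t_r),\qquad I(t_1,\dots,t_r)=\E_{\gamma\in\Gamma}\prod_iF(h_q\gamma t_i). \]

Put $Q_0=N^{r+3}$ and $Q_{s+1}=Q_s^J$, where $J$ is large in terms of $r$. For each tuple, let $s\le r^2$ be least such that no $H_q(t_i^{-1}t_{i'})$ lies in $(Q_s,Q_{s+1}]$. By submultiplicativity, the relation $H_q(t_i^{-1}t_{i'})\le Q_s$ is an equivalence relation. We call its classes {\it clusters}.

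Let $t_P$ be the first member of the cluster $P$. For $i\in P$, write $t_i=t_Pb_i$, and let $(d_i,\zeta_i)$ realize $H_q(b_i)$. Let $d$ be the least common multiple of all the $d_i$. By \eqref{eq:rewrite} and Lemma \ref{lem:omega}(a), there is $n\le Q_s^C$, prime to $q/d$, such that
\[ \prod_{i\in P}F(h_q\gamma t_i)=\psi_{P,\gamma}(h_{q/d}\gamma t_P). \]
Here $\psi_{P,\gamma}$ has level $n$ and norm at most $Q_s^C$, and depends only on $\gamma$ modulo $\Gamma(n)$. For distinct clusters, $H_{q/d}(t_P^{-1}t_{P'})\ge Q_s^{J-r}$. In view of Proposition \ref{prop:moduli}(i), Theorem \ref{thm:joint} applies on each coset of $\Gamma(n)$, with $Q=Q_s^C$, and gives
\[ I(t_1,\dots,t_r)=\E_\gamma\prod_P\int\psi_{P,\gamma}+O(N^{-r}). \]
The errors contribute $O(N^{-r/2})$ to $\E S_j^r$. There are three kinds of main term.

If some cluster is a singleton, the main term vanishes, because $\int F=0$.

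If there is no singleton and some cluster has at least three elements, there are at most $(r-1)/2$ clusters. Since $Q_s$ is a bounded power of $N$, Proposition \ref{prop:moduli}(ii) shows that there are at most $N^{(r-1)/2+o(1)}$ such tuples. The main terms are bounded, so their contribution tends to zero.

Finally, suppose that every cluster is a pair $\{t_P,t_Pb_P\}$. By \eqref{eq:mean}, the main term is $O((\max_PH_q(b_P))^{-c})$. By (ii), the tuples with $\max_PH_q(b_P)>H$ contribute $O(H^{-c/2})$, uniformly in $j$. By (iii), for large $j$ the classes of height at most $H$ correspond bijectively to the elements $b\in\Lambda$ with $\|b\|\le H$, and their height is realized by $(1,b)$. For these, $\int\psi_{P,\gamma}=\int F(zb_P)F(z)\,dz$. Given a pairing and such elements $b_P$, all but $o(N^{r/2})$ of the choices of $(t_P)_P$ produce exactly this system of clusters, again by (ii). There are $(r-1)!!$ pairings. Letting $j\to\infty$ and then $H\to\infty$ gives the Gaussian moments. \qed

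\section{Vanishing of the Variance}\label{sec:coboundary}

\subsection{The cohomological equation}

\begin{proposition}\label{prop:solve}
If $f\in C^s(X)$, $\mu(f)=0$ and $\sigma^2(f)=0$, then $f$ is a coboundary with transfer functions locally of class $C^{s'}$ for all $s'<s$.
\end{proposition}

\begin{proof}
We work on $\Gamma_0\backslash G$ and average over $M$ at the end. The construction does not depend on $s$, so we may take $s$ finite. By the Cauchy--Schwarz inequality, $\sigma(f,g)=0$ for every test function $g$. That is, $\int_Bf(xa)\,da=0$ as a distribution.

{\it Suspension.} Let $\mf b=\R^k\times\R^l$ be the span of $\log B$, and let $m=k+l$. It acts on $Y=\Gamma_0\backslash G\times\R^l/\Z^l$ by translations in both factors. Choose $\phi\in C_c^\infty((0,1)^l)$ of integral $1$, and define $g$ on $Y$ by $g(x\exp w,w)=\phi(w)f(x)$ for $w\in[0,1]^l$. Write $g_v$ for its translate by $v\in\mf b$. By \eqref{eq:tau},
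\begin{equation}\label{eq:decay}
|\langle g_v,\psi\rangle|\ll e^{-c|v|}\|\psi\|_{C^1},
\end{equation}
and our hypothesis gives $\int_{\mf b}g_v\,dv=0$. It suffices to write $g$ as a sum of derivatives along $\mf b$ of functions of the required regularity. Indeed, integrating such an equation over the points $(x\exp w,w)$, $w\in[0,1]^l$, recovers $f$ and turns the last $l$ derivatives into differences. For continuous solutions, this is justified by first mollifying along $\mf b$.

{\it Cones.} Choose a frame $Z_i$ on $Y$ consisting of eigenvectors of $\ad\mf b$, with weights $\chi_i$, together with the coordinate fields of the torus, with weight $0$. If $\chi_i(v)\ge0$, then $g_v$ is uniformly $C^s$ along $Z_i$. Identify $\mf b$ with its dual. Choose $v_i$ very close to $\chi_i$, such that any $m$ of the $v_i$ are independent. Then, for every nonempty set $I$ of indices:
\begin{equation}\label{eq:cone}
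\text{each $v=\textstyle\sum_{i\in I}t_iv_i$ with $t_i\ge0$ satisfies $\chi_i(v)\ge0$ for some $i\in I$.}
\end{equation}
Indeed, suppose not, and normalize $\sum t_i=1$. Then $0$ is outside the convex hull of $\{\chi_i\}_{i\in I}$, so $\chi=\sum t_i\chi_i$ is bounded away from $0$. Since $v$ is close to $\chi$, we get $\chi(v)>0$, a contradiction.

On $\mc D'(Y)\otimes\bigwedge\mf b$, consider the Koszul differential
\[ \partial(u\otimes w_1\wedge\dots\wedge w_j)=\sum_p(-1)^{p-1}(w_pu)\otimes w_1\wedge\dots\widehat{w_p}\dots\wedge w_j . \]
For a tuple $I=(i_1,\dots,i_j)$, put
\[ W_I=(-1)^j\Big(\int_{[0,\infty)^j}g_{t_1v_{i_1}+\dots+t_jv_{i_j}}\,dt\Big)\otimes v_{i_1}\wedge\dots\wedge v_{i_j}, \]
with $W_\emptyset=g$, and $W_I=0$ if $j>m$ or an index repeats. These integrals converge by \eqref{eq:decay}. We claim that
\begin{equation}\label{eq:zigzag}
\partial W_I=\sum_p(-1)^{p-1}W_{I\setminus i_p}\qquad(1\le j\le m+1).
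\end{equation}
Both sides vanish if an index repeats. Otherwise, for $j\le m$, this is the fundamental theorem of calculus. For $j=m+1$, the right side integrates $g_v$ against the signed sum of the indicator functions of the cones over the faces of the simplex $[v_{i_1},\dots,v_{i_j}]$. That sum is almost everywhere constant, being the degree of the boundary of the simplex about $0$. So the right side is a multiple of $\int_{\mf b}g_v\,dv=0$.

{\it Gluing.} Choose properly supported pseudodifferential operators $\Pi_i$ of order $0$, with $\sum\Pi_i=\operatorname{id}$, such that $\Pi_i$ has microsupport in $\{\xi:\xi(Z_i)\ne0\}$. The operators $\Pi_i'=[\partial,\Pi_i]$ also have order $0$ and microsupport in this set. They anticommute with $\partial$ and sum to $0$. Summing over tuples of length $j$, put
\[ U_j=\sum_I\Pi_{i_1}\Pi'_{i_2}\cdots\Pi'_{i_j}W_I,\qquad R_j=\sum_I\Pi'_{i_1}\Pi'_{i_2}\cdots\Pi'_{i_j}W_I . \]
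Substitute \eqref{eq:zigzag} into $\partial U_j$. Since $\sum\Pi'_i=0$, only the term omitting $i_1$ survives, so
\[ \partial U_j=R_j+(-1)^{j-1}R_{j-1}\qquad(1\le j\le m+1). \]
As $R_0=g$ and $R_{m+1}=0$, we obtain $g=\partial U$, where $U\in\mc D'(Y)\otimes\mf b$ is a signed sum of the $U_j$.

{\it Regularity.} Each component of $U_j$ is a sum of integrals of $\Pi g_v$ over cones indexed by tuples $I$. Here $\Pi$ has order $0$, and on its microsupport $\xi(Z_i)\ne0$ for every $i\in I$. By \eqref{eq:cone}, each $g_v$ that occurs is uniformly $C^s$ along one of these $Z_i$.

Work in a flow box for that field. Up to a smoothing operator, $\Pi$ factors through a Fourier multiplier supported where $|\xi(Z_i)|\ge c|\xi|$. The part of $g_v$ in this region at frequency $2^p$ is uniformly $O(2^{-ps})$. Operators of order $0$ preserve the H\"older--Zygmund spaces $C^s_*$ \cite[Chapter 13]{taylor}. Thus $\Pi g_v$ is locally bounded in $C^s_*$, uniformly in $v$. By \eqref{eq:decay}, it decays exponentially in a local $C_*^{-C}$ norm. By interpolation, it decays exponentially in $C^{s'}$ on compact sets, for each $s'<s$. So the integrals converge in $C^{s'}$ on compact sets.
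\end{proof}

\subsection{Proof of Theorem \ref{thm:dense} and Corollary \ref{cor:livsic}}

Let $X$ be compact, let $\mc D$ be an invariant distribution with $\mc D(1)=0$, and let $f_1,\dots,f_p$ be smooth. By Theorem \ref{thm:main} and the Cram\'er--Wold device, the vector $(\Delta_{\mc O_j}(f_i))_i$ converges in law to a Gaussian vector with covariance $\sigma(f_i,f_{i'})$. The support of this law is the annihilator of the space of $(c_i)$ with $\sigma^2(\sum c_if_i)=0$. By Proposition \ref{prop:solve}, such a combination is a constant plus a coboundary with smooth transfer functions, so $\mc D$ annihilates it. Hence $(\mc D(f_i))_i$ lies in the support. Every neighborhood of this vector therefore contains $(\Delta_{\mc O_j}(f_i))_i$ with positive probability once $j$ is large. This proves Theorem \ref{thm:dense}.

In Corollary \ref{cor:livsic}, (a) implies (b) because coboundaries have zero periods. If (b) holds, Theorem \ref{thm:main} forces the common value to be $\mu(f)$, which gives (c). A nondegenerate Gaussian is not bounded above, so (c) implies (d). Finally, (d) implies (a) by Proposition \ref{prop:solve}. \qed

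\end{document}
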